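# Jet differentials and Lang's conjecture for surfaces modulo $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a surface of general type over a number field. We show that there is $c>0$ such that, for all primes $p$ outside a set of density zero, every rational or elliptic curve of degree at most $p^c$ on the reduction of $X$ comes from one of the finitely many such curves on $X_{\overline{\mathbb Q}}$. The statement is false for $c=1$. We obtain the same range for logarithmic pairs, for Vojta's inequality for such curves on arbitrary surfaces, and for general surfaces of degree at least $5$ in $\mathbb P^3$.

These results combine recent finiteness theorems in characteristic zero with a lifting theorem for the algebraic solutions of a jet differential equation. The lifting theorem holds in families and for curves of any genus.

# Introduction

## 1. Special curves and jet differentials

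### Lang's conjecture for surfaces

Let $X$ be a smooth projective surface over an algebraically closed field, and let $D$ be a reduced divisor with simple normal crossings, possibly empty. For an integral curve $C\not\subset D$ with normalization $f:Y\to X$, put
$$\chi(C)=2g(Y)-2+\#f^{-1}(D).$$
We call $C$ *special* if $\chi(C)\le 0$. When $D$ is empty, the special curves are the rational and elliptic curves.

The algebraic part of the conjectures of Green–Griffiths [GG80] and Lang [Lan86] predicts that, in characteristic zero, there are finitely many special curves as soon as $K_X+D$ is big. Bogomolov [Bog77] proved this for surfaces of general type with $c_1^2>c_2$. The general case appears in two recent preprints of Guo, Hou and Xie, which rely on the Witt jet estimates of [Ope26].

**Theorem 1** ([GHX26a, Theorems 1.2, 1.4, 1.6], [GHX26b, Theorem 1.3]). *Over $\mathbb C$, the following hold.*

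1. *If $K_X+D$ is big, then $(X,D)$ has finitely many special curves.*
2. *For any pair $(X,D)$, any ample $H$ and any $\epsilon>0$, only finitely many special curves satisfy $(K_X+D)\cdot C>\epsilon\,H\cdot C$.*
3. *Let $e\ge5$. A Zariski general surface of degree $e$ in $\mathbb P^3$ has no special curve. The same holds for $(\mathbb P^2,D)$ with $D$ Zariski general of degree $e$.*

### Positive characteristic

Cadorel [Cad26] has extended Demailly's existence theorem for jet differentials [Dem11] to every characteristic, with a view to hyperbolicity questions over such fields. One cannot hope for Theorem 1 itself there, since many Fermat surfaces of general type are unirational [Shi74].

For a fixed surface over a number field, one may still ask how large the degree of a new special curve on its reduction must be. If $p\equiv-1\pmod e$, the Fermat surface of degree $e\ge 5$ contains rational curves of degree $(p+1)/e$ (Example 3.2). The best possible statement would therefore be the following.

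**Question.** *Let $(X,D)$ be defined over a number field, with $K_X+D$ big. Is there $c>0$ such that, for all large $p$, every special curve of degree at most $cp$ on the reduction comes from characteristic zero?*

A linear range of this kind is known for the gcd inequality on $\mathbb G_m^2$, by Corvaja and Zannier [CZ13]. For an arbitrary surface, one can apply the arithmetic Nullstellensatz to the space of maps of degree $d$. The number of unknowns then grows linearly with $d$, and the available bounds are exponential in this number (see [DOSS19]). This approach stops at degrees of order $\log p$ for almost all primes, and $\log\log p$ for all primes.

## 2. Main results

### A polynomial range

In the next two statements, we fix a projective embedding of $X$ and a model over a localization of the ring of integers. A *reduction modulo $p$* is a geometric fiber of characteristic $p$.

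**Theorem 2.** *Let $(X,D)$ be a pair as above, defined over a number field, with $K_X+D$ big. There is $\kappa\ge1$ with the following properties.*

1. *Let $0<c<1/\kappa$. For all primes $p$ outside a set having $O(x^{\kappa c})$ elements up to $x$, every special curve of degree at most $p^c$ on a reduction modulo $p$ is the reduction of one of the finitely many special curves of $(X,D)_{\overline{\mathbb Q}}$.*
2. *For every large prime $p$, the same holds in degree at most $(\log p)^{1/\kappa}$.*

By the Fermat example, the first item fails for $c=1$, on a set of primes of positive density. A power of $p$ is thus the correct shape for the range.

We also obtain Vojta's inequality for special curves, with no positivity assumption, and an algebraic form of the Kobayashi conjecture for surfaces.

**Theorem 3.** *Let $(X,D)$ be any pair as above over a number field, and let $\epsilon>0$. In the two ranges of Theorem 2, with $\kappa$ depending also on $\epsilon$, every special curve on a reduction satisfies*
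$$(K_X+D)\cdot C\le\epsilon\deg C,$$
*apart from the reductions of finitely many curves of $X_{\overline{\mathbb Q}}$.*

**Theorem 4.** *Let $e\ge5$. There is a nonempty open subscheme $S$ of the space of surfaces of degree $e$ in $\mathbb P^3_{\mathbb Z}$ such that, in the two ranges of Theorem 2, no surface parametrized by a geometric point of $S$ of characteristic $p$ contains a special curve. The same holds for the pairs $(\mathbb P^2,D)$ with $\deg D=e$.*

### The lifting theorem

These three results follow from Theorem 1 and from the next statement, whose proof is independent of [GHX26a], [GHX26b] and [Ope26]. Families of pairs and lifts of curves are defined in the section on notation. A lift keeps the degree, the geometric genus and the number of points over $D$.

**Theorem 5.** *Let $(\mathcal X,\mathcal D)\to S$ be a family of pairs. Let $F$ be a $\mathbb Q$-line bundle on $\mathcal X$ such that $K_{\mathcal X/S}+\mathcal D-F$ is big on every fiber of characteristic zero. There are constants $a,\kappa$ and positive integers $N_d$ $(d\ge2)$, with*
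$$\log N_d<d^{\kappa},$$
*such that the following holds. If $p\nmid N_d$, then any curve $C$ on a geometric fiber of characteristic $p$ which satisfies*
$$\deg C\le d\qquad\text{and}\qquad F\cdot C>a\max(\chi(C),0)$$
*lifts to characteristic zero.*

Jet differentials serve here to *bound the number of unknowns*. A curve as in Theorem 5 satisfies a fixed differential equation. On a surface, one equation is enough to make it a trajectory of one of finitely many polynomial vector fields. The curve is then determined by an initial condition, which lies in an affine space whose dimension does not depend on $d$.

Its equations and its branch points are expressed in terms of this initial condition by polynomials of degree and logarithmic height $d^{O(1)}$. Elimination in a fixed number of variables preserves such bounds. The genus needs no equations of its own: we lift the curve so that its branch points do not collide, and apply Abhyankar's lemma.

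Several ingredients are borrowed. The passage from a jet differential to foliations goes back to Bogomolov [Bog77] in order one, and it is used in all orders in [GHX26a]. The determinants of Chapter 2 are variants of the extactic determinants of [Per01]; see also [BCCW16]. The elimination procedure is that of Collins [Col75], and the use of tame covers follows Grothendieck [SGA1] and Fulton [Ful69]. Chang, Kerr, Shparlinski and Zannier [CKSZ14] obtained an analogous polynomial range, for almost all primes, for torsion points on subvarieties of tori.

### What remains open

We do not answer the Question. Our exponent is small, and the polynomial range misses a thin set of primes. We also prove nothing about Lang's conjecture in dimension three or more, where one differential equation leaves infinitely many Taylor coefficients free.

## 3. Organization of the text

**Chapter 1** produces the differential equation and replaces it with finitely many vector fields.

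**Chapter 2** lifts the algebraic trajectories of such a vector field. This is the main step.

**Chapter 3** derives Theorems 2 to 5 and gives the Fermat example.

**Annex A** contains the elimination lemmas.

# Notation and terminology

### Coefficient rings

- $\Bbbk$ is an algebraically closed field of characteristic $p>0$, and $W$ is its ring of Witt vectors.
- $\overline W$ is the integral closure of $W$ in an algebraic closure of its fraction field. It is a valuation ring with residue field $\Bbbk$.
- A *finite extension* of $W$ is the integral closure of $W$ in a finite extension of its fraction field. It is a complete discrete valuation ring with residue field $\Bbbk$.

### Families and lifts

- A *family of pairs* consists of a scheme $S$ of finite type over $\mathbb Z$, a closed subscheme $\mathcal X\subset\mathbb P^n_S$, smooth over $S$ with geometrically connected fibers of dimension $2$, and a relative simple normal crossings divisor $\mathcal D$.
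- A *curve* on a fiber $X_\sigma$, with $\sigma\in S(\Bbbk)$, is an integral curve not contained in $\mathcal D$. Degrees are taken in $\mathbb P^n$.
- Such a curve $C$ *lifts* if there are a finite extension $R$ of $W$, a point $\tilde\sigma\in S(R)$ above $\sigma$, a smooth projective curve $\mathcal Y$ over $R$ and a morphism $f:\mathcal Y\to\mathcal X_{\tilde\sigma}$ with the following properties. The special fiber of $f$ is the normalization of $C$. The generic fiber of $f$ is birational onto its image. The support of $f^{-1}(\mathcal D)$ is a disjoint union of sections.

### Polynomials

- $\|Q\|$ is the sum of the absolute values of the coefficients of $Q\in\mathbb Z[z_1,\dots,z_s]$.
- The *size* of a finite set $\mathcal P$ of such polynomials is the least integer $b\ge2$ which bounds $\#\mathcal P$, as well as $\deg Q$ and $\log\|Q\|$ for all nonzero $Q\in\mathcal P$.
- A point $\alpha\in\overline W^{\,s}$ is *faithful* for $\mathcal P$ if each $Q(\alpha)$, for $Q\in\mathcal P$, is either zero or a unit. Equivalently, the same elements of $\mathcal P$ vanish at $\alpha$ and at its reduction.

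# Chapter 1. Differential equations for curves of small genus

*In this chapter, $k!$ is invertible on the base whenever jets of order $k$ are used. We may thus work with ordinary derivatives instead of Hasse–Schmidt derivatives.*

## 1.1. Existence and vanishing

We write $E_{k,m}\Omega_X(\log D)$ for the bundle of logarithmic jet differentials of order $k$ and weight $m$. Take étale coordinates $x_i$ in which $D$ is a union of coordinate hyperplanes. A local frame is then given by the monomials of weight $m$ in the $(\log x_i)^{(j)}$, for the coordinates defining $D$, and the $x_i^{(j)}$, for the others, with $1\le j\le k$.

This bundle is defined in families and is compatible with pullback by morphisms of pairs. It has a filtration whose graded object is
$$\bigoplus_{l_1+2l_2+\dots+kl_k=m}S^{l_1}E\otimes\dots\otimes S^{l_k}E,\qquad E=\Omega_X(\log D).\tag{1.1}$$

We use the following twisted form of Demailly's theorem.

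**Theorem 1.1.** *Let $(X,D)$ be a smooth projective surface with a simple normal crossings divisor, over a field of characteristic zero. Let $F$ be a $\mathbb Q$-line bundle such that $K_X+D-F$ is big. Then there are integers $k,m,q\ge1$, with $qF$ a line bundle, such that*
$$H^0\big(X,E_{k,m}\Omega_X(\log D)\otimes\mathcal O(-qF)\big)\ne0 .$$

*Proof.* For $D=0$, see [Dem11, Theorem 2.37 and Corollary 2.38]; the logarithmic theory is developed in [CDDR24]. We indicate how the statement follows from [Cad26], whose estimates involve only the graded object (1.1).

We may assume that the field is algebraically closed. Pass to a generically finite cover on which $E$ has a filtration by line bundles. After adding an effective $\mathbb Q$-divisor to $F$ and taking a further finite cover, $F$ is a line bundle and $\det E-F$ is ample.

As in the proof of [Cad26, Proposition 5.3.1], apply [Cad26, Theorem 5.2.4] with $j=1$ and $N=-F$. It shows that $h^0-h^1>0$ for (1.1) twisted by $-qF$, where
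$$q=\frac m{2k}\Big(1+\frac12+\dots+\frac1k\Big),\qquad m\gg k\gg1,$$
and $m$ is divisible enough. By [Cad26, Lemma 3.3.4], the same inequality holds for the filtered bundle. We get a nonzero section on the cover, and its norm is a nonzero section on $X$, for multiples of $m$ and $q$. ∎

Let $P$ be a jet differential with values in a line bundle. We say that a curve with normalization $f:Y\to X$ is a *solution* of $P$ if $f^*P=0$.

**Lemma 1.2.** *Let $P$ be a section of $E_{k,m}\Omega_X(\log D)\otimes\mathcal O(-qF)$ over $\Bbbk$. Every curve $C$ with $F\cdot C>\frac mq\max(\chi(C),0)$ is a solution of $P$.*

*Proof.* Let $\Sigma=f^{-1}(D)_{\rm red}$. The pullback $f^*P$ is a section of $E_{k,m}\Omega_Y(\log\Sigma)\otimes f^*\mathcal O(-qF)$. By (1.1), this bundle is filtered by line bundles of degrees $l\,\chi(C)-q\,F\cdot C$, with $1\le l\le m$. All these degrees are negative. ∎

## 1.2. Differential charts

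*In this section, $(\mathcal X,\mathcal D)$ is a family of pairs over $S=\operatorname{Spec}A$, where $A$ is a finitely generated domain of characteristic zero.* The scheme $\mathcal X$ is then integral.

**Definition 1.3.** A *differential chart* consists of:

- (a) a numbering $X_0,\dots,X_n$ of the homogeneous coordinates; we put $u_i=X_i/X_0$ and $x=u_1$;
- (b) a polynomial $h\in A[u_1,\dots,u_n]$ such that the affine open set $U=\mathcal X\cap\{X_0\ne0,\ h\ne0\}$ does not meet $\mathcal D$;
- (c) a finitely generated $\mathcal O(U)$-algebra $B$, with an $A$-linear derivation $\partial$ such that $\partial x=1$.

A curve $C\subset X_\sigma$ is a *trajectory* of the chart if it meets $U$, if $\Bbbk(C)$ is finite and separable over $\Bbbk(x)$, and if the restriction map $\mathcal O(U)\to\Bbbk(C)$ extends to a ring homomorphism $\phi:B\to\Bbbk(C)$ such that
$$\phi\circ\partial=\frac d{dx}\circ\phi .$$

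**Proposition 1.4.** *Let $L$ be a line bundle on $\mathcal X$, and let $P$ be a nonzero section of $E_{k,m}\Omega_{\mathcal X/S}(\log\mathcal D)\otimes L$. After inverting a nonzero element of $A$, there are finitely many differential charts such that, on any geometric fiber of characteristic $p$, every solution of $P$ of degree less than $p$ is a trajectory of one of them.*

*Proof.*

*Step 1. Coordinates.* Cover $\mathcal X\setminus\mathcal D$ by finitely many nonempty open sets $U$ as in Definition 1.3 (b). We require that $L$ be trivial on $U$, and that two of the affine coordinates, numbered $x=u_1$ and $y=u_2$, define an étale map $U\to\mathbb A^2_S$. We list each of these sets twice, exchanging $x$ and $y$.

Let $C$ be a solution of degree less than $p$. For one member of the list, $C$ meets $U$ and $x$ is not constant on $C$. Since $[\Bbbk(C):\Bbbk(x)]\le\deg C<p$, this extension is separable.

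*Step 2. An equation for $y$ as a function of $x$.* On $U$, the section $P$ is a nonzero polynomial in the $x^{(j)}$ and $y^{(j)}$, with coefficients in $\mathcal O(U)$. Put $y_0=y$, and introduce variables $y_1,\dots,y_k$ standing for the $d^jy/dx^j$. The chain rule gives a substitution
$$y^{(j)}\longmapsto y_j\,(x^{(1)})^j+\big(\text{a polynomial in }x^{(1)},\dots,x^{(j)},y_1,\dots,y_{j-1}\big).$$
It becomes an isomorphism once $x^{(1)}$ is inverted, so the image of $P$ is nonzero. Expand this image in the $x^{(j)}$, and let $Q\in\mathcal O(U)[y_1,\dots,y_k]$ be a nonzero coefficient.

At the generic point of $C$, the jet algebra of the curve is the polynomial ring $\Bbbk(C)[x^{(1)},\dots,x^{(k)}]$. Since $f^*P=0$, the polynomial $Q$ vanishes on $C$ when $y_j$ is replaced with $d^jy/dx^j$.

The domain $\mathcal O(U)[y_1,\dots,y_k]$ is algebraic over $A[x,y_0,\dots,y_k]$. Hence $Q$ divides a nonzero element $Q_0$ of this subring. This element vanishes on $C$ as well.

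*Step 3. Solving for the top derivative.* Define $Q_1,Q_2,\dots$ as follows. If $Q_i\notin A[x]$, let $y_{l_i}$ be the last variable occurring in $Q_i$, and put $Q_{i+1}=\partial Q_i/\partial y_{l_i}$. As $A$ has characteristic zero, the process ends with a nonzero element of $A[x]$. We invert its leading coefficient in $A$. These choices do not depend on $C$.

The last polynomial does not vanish on $C$, whereas the first one does. So there is an index $i$ such that $Q_i=0$ and $Q_{i+1}\ne0$ on $C$. With $l=l_i$, put
$$B=\mathcal O(U)[y_1,\dots,y_l][Q_{i+1}^{-1}],\qquad \partial'=\frac{\partial}{\partial x}+\sum_{0\le j<l}y_{j+1}\frac{\partial}{\partial y_j},\qquad \partial=\partial'-\frac{\partial' Q_i}{Q_{i+1}}\,\frac{\partial}{\partial y_l}.$$
The derivations $\partial/\partial x$ and $\partial/\partial y_0$ act on $\mathcal O(U)$ by étaleness.

Define $\phi:B\to\Bbbk(C)$ by $\phi(y_j)=d^jy/dx^j$. Differentiating the identity $\phi(Q_i)=0$ gives $\phi(\partial y_l)=d^{l+1}y/dx^{l+1}$. Thus $\phi\circ\partial=\frac d{dx}\circ\phi$, and $C$ is a trajectory of this chart. There are finitely many pairs $(U,i)$. ∎

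# Chapter 2. Lifting algebraic trajectories

*In this chapter, we fix a family as in Section 1.2 and a differential chart $(U,B,\partial)$.*

## 2.1. Statement of the result

**Theorem 2.1.** *There are a constant $\kappa$ and positive integers $N_d$ $(d\ge2)$, with $\log N_d<d^\kappa$, such that every trajectory of degree at most $d$ in characteristic $p\nmid N_d$ lifts.*

To recognize an algebraic trajectory from finitely many Taylor coefficients, we use the following multiplicity estimate. It is stated over $\mathbb C$ in [Gab99], and extends to all fields of characteristic zero by the Lefschetz principle.

**Theorem 2.2** (Gabrielov). *Let $\xi$ be a polynomial vector field on $\mathbb A^s$ in characteristic zero. There is a constant $c_0$, depending only on $s$ and $\deg\xi$, with the following property. Let $\alpha$ be a point with $\xi(\alpha)\neq0$, and let $Q$ be a polynomial of degree at most $e$, where $e\ge1$. If $(\xi^jQ)(\alpha)=0$ for all $j\le c_0e^{2s}$, then $(\xi^jQ)(\alpha)=0$ for all $j$.*

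## 2.2. The polynomials attached to a degree

**Setup 2.3.** Put $w=1/h$ and $\delta=\max(1,\deg h)$. Choose a presentation
$$B=\mathbb Z[z_1,\dots,z_s]/I$$
in which $u_1,\dots,u_n,w$ are among the variables. Lift $\partial$ to a derivation of $\mathbb Z[z]$ with $\partial x=1$, and keep the same name for it. The corresponding vector field has no zero. None of these data depends on $d$.

Let now $d\ge2$. Put $\Lambda=4n^2d^{2n}$, and consider the set of linear forms
$$\mathcal V=\{u_1,\dots,u_n,w\}\cup\{v_\lambda\mid\lambda=0,1,\dots,\Lambda\},\qquad v_\lambda=\sum_{i=1}^n\lambda^iu_i .$$

Take $v\in\mathcal V$, and integers $0\le\mu\le\delta d$ and $1\le\nu\le d$. Let $e_1,\dots,e_r$ be the monomials $T^iV^j$ with $i\le\mu$ and $j\le\nu$, so that $r=(\mu+1)(\nu+1)$. We define
$$G_{v,\mu,\nu}=\det\begin{pmatrix}e_1(T,V)&\cdots&e_r(T,V)\\ e_1(x,v)&\cdots&e_r(x,v)\\ \vdots&&\vdots\\ \partial^{r-2}e_1(x,v)&\cdots&\partial^{r-2}e_r(x,v)\end{pmatrix}=\sum_{l=1}^r g_l(z)\,e_l(T,V).\tag{2.1}$$
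We attach to it the polynomials
$$E_{v,\mu,\nu,j}=\sum_{l=1}^r g_l\cdot\partial^j\big(e_l(x,v)\big)\in\mathbb Z[z],\qquad 0\le j\le c_0\big((\delta+1)d\big)^{2s},\tag{2.2}$$
$$\Delta_{v,\mu,\nu}=\operatorname{Res}_V\Big(G_{v,\mu,\nu},\frac{\partial G_{v,\mu,\nu}}{\partial V}\Big)\in\mathbb Z[z][T].\tag{2.3}$$
The resultant is taken with formal degrees $\nu$ and $\nu-1$. Up to sign, it is the product of the discriminant and the coefficient of $V^\nu$.

Let $\mathcal R_d$ be the set of all the polynomials (2.3). Let $\mathcal P_d\subset\mathbb Z[z]$ be the union of a fixed finite set of generators of $I$, of all the polynomials (2.2), and of the set $\operatorname{El}(\mathcal R_d)$ given by Lemma A.1.

**Lemma 2.4.** *The sizes of $\mathcal R_d$ and $\mathcal P_d$ are bounded by a power of $d$.*

*Proof.* The number of indices $(v,\mu,\nu,j)$ is polynomial in $d$, and so are $r$ and $\log\|e_l(x,v)\|$. There is a constant $c_1$ such that
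$$\deg\partial Q\le\deg Q+c_1,\qquad\|\partial Q\|\le c_1\deg Q\cdot\|Q\| .$$
So all the derivatives $\partial^j(e_l(x,v))$ that occur have degree and logarithmic norm bounded by a power of $d$.

A determinant of order $\rho$, whose entries have degree at most $e$ and norm at most $H$, has degree at most $\rho e$ and norm at most $\rho!\,H^\rho$. This deals with (2.1), (2.2) and (2.3). Lemma A.1 deals with $\operatorname{El}(\mathcal R_d)$. ∎

With the notation of Proposition A.2, we put
$$N_d=N(\mathcal P_d)\cdot M_d!\,,\qquad M_d=\max\big(\Lambda,\ 2\delta d^2,\ 2\operatorname{size}(\mathcal R_d)\big).\tag{2.4}$$
Since $s$ does not depend on $d$, we have $\log N_d<d^\kappa$ for a suitable $\kappa$.

## 2.3. Recovering the equations from an initial condition

*From now on, $p\nmid N_d$, and $C\subset X_\sigma$ is a trajectory of degree at most $d$, with normalization $Y$.*

For $v\in\mathcal V$, let $G_v\in\Bbbk[T,V]$ be an irreducible polynomial with $G_v(x,\phi(v))=0$. Let $(\mu_v,\nu_v)$ be its bidegree. The functions $x$ and $\phi(v)$ have degrees at most $d$ and $\delta d$ on $Y$, so
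$$0\le\mu_v\le\delta d,\qquad 1\le\nu_v\le d .$$
If $v\ne w$, we even have $\mu_v\le d$. The polynomial $G_v$ is separable in $V$. Its resultant $\Delta_v\in\Bbbk[T]$, defined as in (2.3), is therefore nonzero.

**Lemma 2.5.** *Applying $\phi$ to the coefficients of $G_{v,\mu_v,\nu_v}$ gives $\gamma_vG_v$, for some $\gamma_v\in\Bbbk(C)^\times$.*

*Proof.* A polynomial of bidegree at most $(\mu_v,\nu_v)$ which vanishes at $(x,\phi(v))$ is a scalar multiple of $G_v$. Hence the functions $e_l(x,\phi(v))$ span a $\Bbbk$-vector space of dimension $r-1$. Their poles are bounded by a divisor of degree at most $2\delta d^2<p$.

Take a point of $Y$ where $x$ and $\phi(v)$ are regular and where $x$ is unramified. Choose a basis of this vector space whose orders of vanishing $o_1<\dots<o_{r-1}$ at the point are distinct. These orders lie in $[0,p-1]$. Up to a nonzero constant, the lowest coefficient in the expansion of the Wronskian of the basis is $\prod_{i<j}(o_j-o_i)$, which is nonzero in $\Bbbk$.

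So the last $r-1$ rows of (2.1) have rank $r-1$ after applying $\phi$. The kernel of this matrix is a line. It contains the coefficient vector of $G_v$, and it is spanned by the vector of signed maximal minors. ∎

## 2.4. Proof of Theorem 2.1

*Step 1. We lift an initial condition.* Choose a point $c\in Y$ at which all the $\phi(z_i)$ are regular, $x-x(c)$ is a uniformizer, and
$$\gamma_v(c)\ne0,\qquad\Delta_v(x(c))\ne0\qquad(v\in\mathcal V).$$
Only finitely many points are excluded. Put $z(c)=(\phi(z_i)(c))_i\in\Bbbk^s$.

By Proposition A.2, the point $z(c)$ has a lift $\alpha\in\overline W^{\,s}$ which is faithful for $\mathcal P_d$. Put
$$\tilde G_v=G_{v,\mu_v,\nu_v}(\alpha;T,V),\qquad\tilde\Delta_v=\Delta_{v,\mu_v,\nu_v}(\alpha;T).$$
By Lemma 2.5, these polynomials reduce to nonzero scalar multiples of $G_v$ and $\Delta_v$. By Lemma A.1, each $\tilde\Delta_v$ has a unit as its leading coefficient, and

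$$\text{distinct roots of }\ \prod_{v\in\mathcal V}\tilde\Delta_v\ \text{ have distinct reductions.}\tag{2.5}$$

Let $R$ be a finite extension of $W$ containing these roots and the coordinates of $\alpha$. Let $\mathbb K$ be its fraction field.

The generators of $I$ vanish at $z(c)$, hence at $\alpha$. So $\alpha$ defines a homomorphism $B\to R$. Its restriction to $A$ is a point $\tilde\sigma\in S(R)$ above $\sigma$.

*Step 2. The formal trajectory through $\alpha$ is algebraic.* Consider the Taylor homomorphism
$$B\longrightarrow\mathbb K[[t]],\qquad b\longmapsto\hat b=\sum_{j\ge0}\alpha(\partial^jb)\,\frac{t^j}{j!}.$$
We have $\hat x=\alpha(x)+t$. Since $\partial$ kills $A$, the arc $(\hat u_1,\dots,\hat u_n)$ lies in the generic fiber of $U_{\tilde\sigma}$.

Let $v\in\mathcal V$. By Lemma 2.5,
$$E_{v,\mu_v,\nu_v,j}(z(c))=\gamma_v(c)\cdot\Big(\frac{d^j}{dx^j}\,G_v(x,\phi(v))\Big)(c)=0 .$$
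By faithfulness, these polynomials also vanish at $\alpha$. In other words, the derivatives $\partial^j$ of $\tilde G_v(x,v)\in\mathbb K[z]$ vanish at $\alpha$ for all $j$ in the range (2.2). As $\tilde G_v(x,v)$ has degree at most $(\delta+1)d$, Theorem 2.2 gives
$$\tilde G_v(\hat x,\hat v)=0.\tag{2.6}$$

Thus $\mathbb L=\mathbb K(\hat u_1,\dots,\hat u_n)$ is the function field of a curve $\tilde C$ on the generic fiber of $\mathcal X_{\tilde\sigma}$. This curve is geometrically integral, because $\mathbb L\subset\mathbb K((t))$.

Each $\tilde G_v$ has bidegree $(\mu_v,\nu_v)$ and is irreducible over $\mathbb K$. Indeed, take a factorization into two primitive polynomials over $R$. One factor reduces to a multiple of $G_v$, so it already has bidegree $(\mu_v,\nu_v)$, and the other factor is constant.

Since $\Delta_v(x(c))\neq0$, the value of $\partial\tilde G_v/\partial V$ at $(\alpha(x),\alpha(v))$ is a unit of $R$. Equation (2.6) determines the coefficients of $\hat v$ recursively from its constant term, dividing only by this unit. The same recursion holds over $\Bbbk$. Therefore

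$$\hat v\in R[[t]],\quad\text{and }\hat v\text{ reduces to the expansion of }\phi(v)\text{ at }c.\tag{2.7}$$

*Step 3. We choose a common plane model.* By (2.6) applied to the $u_i$, we have $[\mathbb L:\mathbb K(\hat x)]\le d^n$. Each function $\hat u_i$ then has degree at most $d^{n+1}$ on $\tilde C$, so that $\deg\tilde C\le nd^{n+1}$.

We look for $\lambda\in\{0,\dots,\Lambda\}$ such that, on both $C$ and $\tilde C$:

- (a) $x$ and $v_\lambda$ generate the function field;
- (b) the polar divisor of $v_\lambda$ on the normalization is the pullback of the hyperplane $X_0=0$.

Condition (a) asks $v_\lambda$ to separate the embeddings of the function field over the subfield generated by $x$. Each pair of embeddings excludes the roots of a nonzero polynomial in $\lambda$ of degree at most $n$. For (b), each geometric point above $X_0=0$ excludes the roots of such a polynomial.

The integers $0,\dots,\Lambda$ are distinct in $\Bbbk$, by (2.4). So the number of excluded values is at most
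$$nd^2+nd^{2n}+nd+n^2d^{n+1}\le\Lambda,$$
and a suitable $\lambda$ exists.

Put $v_*=v_\lambda$. By (a) and (b), the degree of $C$ is the degree of $G_{v_*}$ in $T$, and the degree of $\tilde C$ is the degree of $\tilde G_{v_*}$ in $T$. Hence
$$\deg\tilde C=\deg C.\tag{2.8}$$

*Step 4. We construct a smooth model.* Let $\mathcal Z\subset\mathbb P^1_R$ be the union of the section at infinity and of the sections given by the roots of all the $\tilde\Delta_v$. These sections are pairwise disjoint, by (2.5) and because the roots are integral. Let $\pi:\mathcal Y\to\mathbb P^1_R$ be the normalization of $\mathbb P^1_R$ in $\mathbb L=\mathbb K(\hat x,\hat v_*)$.

Outside $\mathcal Z$, the resultant $\tilde\Delta_{v_*}$ is invertible. There $\mathcal Y$ is given by the equation $\tilde G_{v_*}=0$, and $\pi$ is finite étale.

Let $\tau$ be a local equation for a section of $\mathcal Z$. The completed local ring of $\mathbb P^1_R$ at the closed point of this section is $R[[\tau]]$. The cover is étale over $R[[\tau]][\tau^{-1}]$. It is tamely ramified along $\tau=0$, since the generic point of this divisor has characteristic zero. By Abhyankar's lemma [SGA1, Exposé XIII, §5], its normalization over $R[[\tau]]$ is a disjoint union of schemes
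$$\operatorname{Spec}R[[\tau^{1/e}]],\qquad p\nmid e .$$

It follows that $\mathcal Y$ is smooth over $R$, and that $\pi^{-1}(\mathcal Z)_{\rm red}$ is a disjoint union of sections. The special fiber of $\mathcal Y$ is smooth and projective, and a dense open subset of it is open in the plane curve $G_{v_*}=0$. By (a), this special fiber is $Y$.

*Step 5. We extend the map.* The morphism $\pi$ is étale at $c$. The pair $(\hat x,\hat v_*)$ identifies the completed local ring of $\mathcal Y$ at $c$ with $R[[t]]$. By (2.7), the rational functions $\hat u_i$ are regular at $c$, and they restrict to the $\phi(u_i)$ on $Y$.

Let $\mathcal H$ be the least effective divisor on $\mathcal Y$ which bounds the poles of all the $\hat u_i$. It does not contain $Y$, and its degree on the fibers is $\deg\tilde C$. The sections $1,\hat u_1,\dots,\hat u_n$ of $\mathcal O(\mathcal H)$ define on $Y$ the normalization map of $C$. Their base divisor on $Y$ thus has degree $\deg\tilde C-\deg C$, which is zero by (2.8).

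By properness, these sections have no common zero on $\mathcal Y$. They define a morphism
$$f:\mathcal Y\longrightarrow\mathcal X_{\tilde\sigma},$$
whose two fibers are the normalizations of $C$ and $\tilde C$.

*Step 6. The boundary.* Since $\mathcal D\cap U=\emptyset$, a point of the generic fiber of $\mathcal Y$ which maps to $\mathcal D$ is a pole of one of the functions $\hat u_1,\dots,\hat u_n,\hat w$. By (2.6), each $\hat v$ is integral over $\mathbb K[T,\tilde\Delta_v^{-1}]$. So such a point lies above $\mathcal Z$.

The Cartier divisor $f^*\mathcal D$ does not contain $Y$. Its support is therefore the closure of its generic fiber, and is a union of some of the disjoint sections found in Step 4. This shows that $C$ lifts. ∎

**Remark 2.6.** This chapter does not use that the fibers of $\mathcal X$ are surfaces. It applies to the algebraic trajectories of a vector field in any dimension. The restriction to surfaces comes from Proposition 1.4.

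# Chapter 3. Special curves modulo $p$

## 3.1. Proof of Theorem 5

The statement holds for $S$ if it holds for finitely many locally closed subschemes which cover $S$. Indeed, one takes the largest constant $a$ and the product of the integers $N_d$, and one increases $\kappa$. By Noetherian induction, it suffices to treat a nonempty open subset of an integral scheme $S$.

If the generic point of $S$ has characteristic $p_0>0$, take $N_d=p_0$. We may thus assume that $S=\operatorname{Spec}A$, with $A$ a domain of characteristic zero.

Apply Theorem 1.1 to the generic fiber. After shrinking $S$, the integer $k!$ is invertible, and we have a nonzero section $P$ of $E_{k,m}\Omega_{\mathcal X/S}(\log\mathcal D)\otimes\mathcal O(-qF)$. Put $a=m/q$. By Lemma 1.2, every curve with $F\cdot C>a\max(\chi(C),0)$ is a solution of $P$.

Shrink $S$ again as in Proposition 1.4. If $p>d$, such a curve of degree at most $d$ is a trajectory of one of finitely many differential charts. Let $N_d$ be the product of $d!$ and of the integers that Theorem 2.1 attaches to these charts. Then $\log N_d$ is bounded by a power of $d$, and the curve lifts whenever $p\nmid N_d$. ∎

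## 3.2. Proof of Theorems 2, 3 and 4

**Lemma 3.1.** *Suppose that a property holds for all curves of degree at most $d$ in every characteristic $p\nmid N_d$, where $\log N_d<d^\kappa$ for $d\ge2$. Then it holds in the two ranges of Theorem 2.*

*Proof.* Let $p\le x$ be a prime for which the property fails for some curve of degree at most $p^c$. Then $p$ divides the single integer $N_{\lceil x^c\rceil}$, which has $O(x^{\kappa c})$ prime factors.

For the second range, take $d=\lfloor(\log p)^{1/\kappa}\rfloor$. If $p$ is large, then $d\ge2$ and $N_d<p$. ∎

Let $H$ denote the hyperplane class. A lift of a special curve is special and has the same intersection numbers. By the Lefschetz principle, Theorem 1 holds over any algebraically closed field of characteristic zero. For a pair over a number field, the finitely many curves in its first two items are defined over $\overline{\mathbb Q}$.

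*Proof of Theorem 2.* After removing finitely many places, the model is a family of pairs. Choose a rational number $\eta>0$ such that $K_X+D-\eta H$ is big, and apply Theorem 5 with $F=\eta H$.

Every special curve satisfies $F\cdot C>0=a\max(\chi(C),0)$. So it lifts if $\deg C\le d$ and $p\nmid N_d$. The lift is one of the curves of Theorem 1 (1). We conclude by Lemma 3.1. ∎

*Proof of Theorem 3.* We may assume that $\epsilon$ is rational. Apply Theorem 5 with $F=K_X+D-\epsilon H$, so that $K_X+D-F$ is ample. A special curve which violates the inequality has $F\cdot C>0$. If $\deg C\le d$ and $p\nmid N_d$, it lifts to one of the finitely many curves of Theorem 1 (2). We conclude by Lemma 3.1. ∎

*Proof of Theorem 4.* Take a nonempty open set of smooth members as in Theorem 1 (3). Having no special curve is invariant under $\operatorname{Aut}(\mathbb C)$. Replacing the open set with the union of its conjugates, we may assume that it is defined over $\mathbb Q$. Extend it to an open subscheme $S$ over $\mathbb Z$ on which the universal surface, or the universal plane curve, is smooth.

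Apply Theorem 5 with $F=\frac12H$. A special curve of degree at most $d$ in characteristic $p\nmid N_d$ would lift to a special curve on a fiber of characteristic zero, and there is none. We conclude by Lemma 3.1. ∎

## 3.3. The exponent cannot be equal to $1$

The following curves are images of lines on the Hermitian surface. They come from the same covering that gives the unirationality of these Fermat surfaces [Shi74].

**Example 3.2.** Let $e\ge5$, let $p\equiv-1\pmod e$ with $p\ge7$, and put $m=(p+1)/e$. The conic $\alpha^2+\beta^2=-1$ has at least $p-1$ points over $\mathbb F_p$, so it has one with $\alpha\beta\ne0$. For this point,
$$1+t^{p+1}+(\alpha+\beta t)^{p+1}+(\beta-\alpha t)^{p+1}=(1+\alpha^2+\beta^2)(1+t^{p+1})=0 .$$
Hence the map
$$t\longmapsto\big[\,1:t^m:(\alpha+\beta t)^m:(\beta-\alpha t)^m\,\big]$$
takes its values in the Fermat surface $X_0^e+X_1^e+X_2^e+X_3^e=0$.

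The extension $\Bbbk(t)/\Bbbk(t^m)$ is Galois, and no nontrivial substitution $t\mapsto\zeta t$ fixes $(\alpha+\beta t)^m$. So the map is birational onto a rational curve of degree $m$.

For large $p$, this degree exceeds that of every special curve in characteristic zero. Thus Theorem 2 (1) fails for $c=1$, at all large primes $p\equiv-1\pmod e$.

# Annex A. Elimination in a fixed number of variables

We use the following property of the principal subresultant coefficients $\operatorname{psc}_i$; see [BPR06, Chapter 4]. Let $Q$ be a polynomial of degree $e\ge1$ over a field of characteristic zero or greater than $e$. Each $\operatorname{psc}_i(Q,Q')$, for $0\le i<e$, is a minor of the Sylvester matrix of $Q$ and $Q'$. The least $i$ for which it is nonzero is $\deg\gcd(Q,Q')$, and $Q$ then has exactly $e-i$ distinct roots in an algebraic closure.

**Lemma A.1.** *There is an absolute constant $\kappa_0$ with the following property. Let $\mathcal P\subset\mathbb Z[z_1,\dots,z_s][T]$ be a finite set of size $b$. Then there is a set $\operatorname{El}(\mathcal P)\subset\mathbb Z[z_1,\dots,z_s]$, of size at most $b^{\kappa_0}$, such that if $p>2b$ and $\alpha\in\overline W^{\,s}$ is faithful for $\operatorname{El}(\mathcal P)$, then:*

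1. *for each $Q\in\mathcal P$, the polynomial $Q(\alpha,T)$ is zero or has a unit as its leading coefficient;*
2. *the roots of the nonzero polynomials $Q(\alpha,T)$ lie in $\overline W$, and reduction is injective on the set of all these roots.*

*Proof.* For $Q\in\mathcal P$ and $0\le j\le b$, let $Q_{[j]}$ be the sum of the terms of $Q$ of degree at most $j$ in $T$. We put in $\operatorname{El}(\mathcal P)$ all the coefficients in $T$ of the elements of $\mathcal P$, and all the polynomials
$$\operatorname{psc}_i\Big(\Pi,\frac{\partial\Pi}{\partial T}\Big),\qquad\Pi=(Q_1)_{[j_1]}\,(Q_2)_{[j_2]},\qquad Q_1,Q_2\in\mathcal P,\quad 0\le i<j_1+j_2 .$$
Here $\Pi$ is given the formal degree $j_1+j_2$, and $Q_1=Q_2$ is allowed. The bound on the size follows from the determinant estimate in the proof of Lemma 2.4.

Let $\alpha$ be faithful. Each coefficient of $Q(\alpha,T)$ is zero or a unit. This gives the first item and the integrality of the roots.

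Let $Q_1(\alpha,T)$ and $Q_2(\alpha,T)$ be nonzero, of degrees $j_1$ and $j_2$, with $j_1+j_2\geq1$. Their product and its reduction both have degree $j_1+j_2\le2b<p$. By faithfulness, the same subresultant coefficients vanish for the two polynomials. They thus have the same number of distinct roots. Reduction maps the first set of roots onto the second, so it is injective on it. ∎

**Proposition A.2.** *For each $s\ge0$, there is a constant $\kappa(s)$ with the following property. For every finite set $\mathcal P\subset\mathbb Z[z_1,\dots,z_s]$ of size $b$, there is a positive integer $N(\mathcal P)$, with*
$$\log N(\mathcal P)\le b^{\kappa(s)},$$
*such that if $p\nmid N(\mathcal P)$, every point of $\Bbbk^s$ has a lift to $\overline W^{\,s}$ which is faithful for $\mathcal P$.*

*Proof.* We argue by induction on $s$. If $s=0$, let $N(\mathcal P)$ be the product of the absolute values of the nonzero elements of $\mathcal P$.

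If $s\ge1$, apply Lemma A.1 with $T=z_s$, and put
$$N(\mathcal P)=(2b)!\cdot N(\operatorname{El}(\mathcal P)).$$
The bound on $\log N(\mathcal P)$ follows from the induction hypothesis.

Let $p\nmid N(\mathcal P)$, and let $(a',a_s)\in\Bbbk^{s-1}\times\Bbbk$. Choose a lift $\alpha'$ of $a'$ which is faithful for $\operatorname{El}(\mathcal P)$. Let $Z$ be the set of roots of the nonzero polynomials $Q(\alpha',T)$, for $Q\in\mathcal P$.

If $a_s$ is the reduction of an element of $Z$, let $\alpha_s$ be this element, which is unique by Lemma A.1. Otherwise, let $\alpha_s$ be any lift of $a_s$. In both cases, $\alpha_s-\beta$ is zero or a unit for every $\beta\in Z$.

Each nonzero $Q(\alpha',T)$ is a unit times a product of factors $T-\beta$ with $\beta\in Z$. So $Q(\alpha',\alpha_s)$ is zero or a unit, and $(\alpha',\alpha_s)$ is faithful for $\mathcal P$. ∎
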